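\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{rema}[theo]{Remark}
\newtheorem{example}[theo]{Example}
\newcommand{\CH}{{\rm CH}}
\newcommand{\Br}{{\rm Br}}
\newcommand{\alb}{{\rm alb}}
\newcommand{\pr}{{\rm pr}}
\newcommand{\ch}{{\rm ch}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}

\title{Torsion in cohomology and effectivity of zero-cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A variety has bounded $\CH_0$ if, over all extensions of the ground field, its $0$-cycles of degree at least some fixed number are effective. We prove an integral form of Mumford's theorem: a smooth complex projective variety with bounded $\CH_0$ has no torsion in its cohomology of degrees $2$ and $3$. We deduce that a complex surface has bounded $\CH_0$ if and only if its $\CH_0$ group is universally supported on a curve. We also prove that a very general Fano threefold which is neither rational nor birational to a cubic has unbounded $\CH_0$. Voisin had established this for quartic threefolds and for quartic and sextic double solids.
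\end{abstract}

\section{Introduction}

Let $X$ be a smooth projective geometrically irreducible variety over a field $K$. If $X$ is a curve of genus $g$, then by Riemann--Roch a $0$-cycle of degree $\geq g$ on $X$ is effective, that is, rationally equivalent to an effective cycle, and the same bound works over all extensions of $K$. Following \cite[Definition 1.6]{voisinunb}, we say in general that $X$ has \emph{bounded} $\CH_0$ if there is an integer $d$ such that, for every field $L\supset K$, every class of degree $\geq d$ in $\CH_0(X_L)$ is effective. Colliot-Th\'el\`ene \cite{colliot} proved this property for geometrically rational surfaces with a rational point, and it holds for all del Pezzo surfaces in characteristic $0$ (see \cite[Theorem 1.8]{voisinunb}).

This paper is concerned with the problem of deciding which complex varieties have bounded $\CH_0$. By the theorem of Mumford and Roitman \cite{mumford}, \cite{roitman}, such a variety carries no nonzero holomorphic form of degree $\geq 2$. This gives no information on an Enriques surface or on a rationally connected variety, where the $0$-cycles of degree $0$ are torsion over every field. Voisin obtained rationally connected examples by specializing to characteristic $2$, where differential forms can appear.

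\begin{theo}\label{theovoisin} (See \cite[Theorem 1.11]{voisinunb}.) Let $n\geq 3$. A very general complex hypersurface in $\PP^{n+1}$ of even degree $\geq 2\lceil\frac{n+2}{3}\rceil$ has unbounded $\CH_0$. So does the double cover of $\PP^n$ branched along a very general hypersurface of even degree $\geq n+1$.
\end{theo}

Our first result is a topological obstruction, which requires no genericity assumption.

\begin{theo}\label{theomain} Let $X$ be a smooth complex projective variety with bounded $\CH_0$. Then $H^2(X,\Z)$ and $H^3(X,\Z)$ have no torsion.
\end{theo}

Thus every Enriques surface, and the unirational threefold of Artin and Mumford \cite{artinmumford}, have unbounded $\CH_0$. Torsion in these two groups is a classical obstruction to the universal \emph{triviality} of $\CH_0$. Boundedness is a weaker property, as it does not provide a decomposition of the diagonal.

In degree $3$, we prove a quantitative statement. Define the \emph{length} of a $0$-cycle $z=\sum n_PP$ over a field $L$ as $|z|=\sum|n_P|\,[L(P):L]$. If $X$ is an integral complex projective variety and $F_N=\C(X^N)$, the $N$ projections give points $x_1,\ldots,x_N\in X(F_N)$. Let $\lambda_X(N)$ be the smallest length of a $0$-cycle $z$ on $X_{F_N}$ such that
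\begin{eqnarray}\label{eqlambda}
\delta_N:=x_1+\ldots+x_N=z+z_0\,\,{\rm in}\,\,\CH_0(X_{F_N})
\end{eqnarray}
for some $0$-cycle $z_0$ defined over $\C$. We have $\lambda_X(N)\leq N$, and $\lambda_X$ is a bounded function if $X$ has bounded $\CH_0$. We will say that $X$ is \emph{linearly unbounded} if $\lambda_X(N)\geq cN$ for some $c>0$ and all $N$. Recall that, for $X$ smooth, the Brauer group $\Br(X)$ maps onto the torsion subgroup of $H^3(X,\Z)$. By the index of a Brauer class we mean its index at the generic point.

\begin{theo}\label{theoquant} Let $X$ be a smooth complex projective variety and let $\beta\in\Br(X)$ be a class of index $r$, whose image in $H^3(X,\Z)$ has order $m$. Then $m^N$ divides $r^{\lambda_X(N)}$ for every $N$. In particular, $X$ is linearly unbounded if $H^3(X,\Z)$ has torsion.
\end{theo}

\begin{rema}{\rm When $m=r>1$, we get the optimal conclusion $\lambda_X(N)=N$. This is the case for the Artin--Mumford threefold, whose Brauer class is a quaternion class. It is also the case for Enriques surfaces, since period and index agree on surfaces \cite{dejong}.}
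\end{rema}

In dimension $2$, we obtain a complete answer to the boundedness problem.

\begin{theo}\label{theosurf} A smooth complex projective surface $S$ has bounded $\CH_0$ if and only if there is a curve $C\subset S$, possibly reducible, such that $\CH_0(C_L)\rightarrow\CH_0(S_L)$ is surjective for every field $L\supset\C$. If $q(S)=0$, this happens if and only if $\CH_0(S)$ is universally trivial.
\end{theo}

\begin{rema}{\rm Over $\C$, Riemann--Roch on curves is thus the only source of boundedness for surfaces. As pointed out in \cite{voisinunb}, del Pezzo surfaces over nonclosed fields behave differently.}
\end{rema}

Our last result concerns Fano threefolds. Their cohomology has no torsion, but Theorem \ref{theoquant} can be applied to their degenerations, in particular to those constructed by Hassett and Tschinkel \cite{HT}.

\begin{theo}\label{theofano} Let $X$ be a very general member of a deformation family of smooth complex Fano threefolds.

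(a) If $X$ is rational or birational to a smooth cubic threefold, the function $\lambda_X$ is bounded.

(b) In all other cases $X$ is linearly unbounded, hence has unbounded $\CH_0$.
\end{theo}

Theorem \ref{theovoisin} gives unboundedness for quartic threefolds and for quartic and sextic double solids. The new cases include the double Veronese cone, the prime Fano threefolds of degrees $6$, $8$ and $10$, and the divisors of bidegree $(2,2)$ in $\PP^2\times\PP^2$.

\begin{rema}{\rm Rational varieties have bounded $\CH_0$. For the families birational to a cubic, statement (a) only concerns sums of rational points, and we do not decide here whether $\CH_0$ is bounded.}
\end{rema}

The main step is Proposition \ref{propindex}, proved in Section \ref{secindex}. It says that the sum of the $N$ pull-backs of a topologically nontrivial Brauer class to $X^N$ has index growing exponentially with $N$. This index plays the role of the rank of a $2$-form in Mumford's argument. Torsion in degree $2$ is treated in Section \ref{secsym} by studying rational maps from symmetric products. Theorems \ref{theosurf} and \ref{theofano} are proved in Sections \ref{secsurf} and \ref{secfano}.

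\section{Brauer classes on powers and the proof of Theorem \ref{theoquant}}\label{secindex}

For a smooth complex projective variety $X$, every class in $\Br(X)$ is represented by an Azumaya algebra, by Gabber's theorem (see \cite[Chapter 4]{CTS}). An Azumaya algebra of degree $s$ has an underlying topological ${\rm PGL}_s(\C)$-bundle $P$. The image of its class in $H^3(X,\Z)$ is the obstruction $\alpha(P)$ to writing $P$ as the projectivization of a topological vector bundle.

\begin{prop}\label{propindex} Let $\beta\in\Br(X)$ have image of order $m$ in $H^3(X,\Z)$. Then the index of
$$\beta_N:=\pr_1^*\beta+\ldots+\pr_N^*\beta\in\Br(X^N)$$
is divisible by $m^N$.
\end{prop}

We will use the following known description of the index (see \cite{AW}), whose proof we recall.

\begin{lemm}\label{legcd} Let $\beta$ be a Brauer class of index $r$ on a smooth complex projective variety $X$. Then $r$ is an integral combination of degrees of Azumaya algebras of class $\beta$ on $X$.
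\end{lemm}

\begin{proof} Let $\mathcal{A}$ be an Azumaya algebra of class $\beta$ and degree $a$. Its generic fiber has a right module of dimension $ra$, which extends to a coherent $\mathcal{A}$-module. As $X$ is smooth and projective, this module has a finite resolution by $\mathcal{A}$-modules $E_i$ that are locally free over $\mathcal{O}_X$. If $E_i\not=0$, then $\mathcal{E}nd_{\mathcal{A}}(E_i)$ is an Azumaya algebra of class $\beta$ and degree $s_i={\rm rk}(E_i)/a$. Comparing ranks gives $r=\sum(-1)^is_i$.
\end{proof}

Let us first see why the proposition implies the theorem.

\begin{proof}[Proof of Theorem \ref{theoquant}] For a field $L\supset\C$ and a $0$-cycle $z=\sum n_PP$ on $X_L$, the class
$$\beta(z):=\sum n_P\,{\rm cores}_{L(P)/L}\,\beta(P)\in\Br(L)$$
depends only on the class of $z$ in $\CH_0(X_L)$ (see \cite[Chapter 6]{CTS}). It vanishes if $z$ is defined over $\C$.

Restricting the algebras of Lemma \ref{legcd} to $P$, we see that the index of $\beta(P)$ divides $r$. The corestriction of an algebra of degree $s$ along a separable extension of degree $e$ is an algebra of degree $s^e$. Hence the index of $\beta(z)$ divides $r^{|z|}$.

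Take now for $z$ a cycle of length $\lambda_X(N)$ satisfying (\ref{eqlambda}). Then $\beta(z)=\beta(\delta_N)$ is the restriction of $\beta_N$ to the generic point of $X^N$. By Proposition \ref{propindex}, $m^N$ divides $r^{|z|}$.
\end{proof}

By Lemma \ref{legcd} applied to $\beta_N$, Proposition \ref{propindex} follows from the topological statement below. Its proof is an integrality argument for Chern characters, of the kind used to bound indices from below in \cite{kresch}, \cite{AW} and \cite{hotchkiss}. Classes of large index on products go back to Gabber's appendix to \cite{CTgabber}. We also mention \cite{higherbrauer}, where $K$-theoretic invariants of Brauer classes distinguish the symmetric powers of a particular sixfold up to stable birational equivalence.

\begin{lemm}\label{letop} Let $X$ be a connected finite CW complex and let $\alpha\in H^3(X,\Z)$ be of finite order $m$. If $P$ is a ${\rm PGL}_s(\C)$-bundle on $X^N$ with $\alpha(P)=\sum_j\pr_j^*\alpha$, then $m^N$ divides $s$.
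\end{lemm}

\begin{proof} Choose $b\in H^2(X,\Q/\Z)={\rm Hom}(H_2(X,\Z),\Q/\Z)$ with Bockstein $\alpha$. The kernel of the Bockstein map is the image of $H^2(X,\Q)$, which consists of the homomorphisms vanishing on the torsion of $H_2(X,\Z)$. The restriction of $b$ to this torsion subgroup thus has order $m$, and there is a \emph{torsion} class $\sigma\in H_2(X,\Z)$ with $b(\sigma)=1/m$ in $\Q/\Z$.

We represent $\sigma$ by a map $f:\Sigma\rightarrow X$, where $\Sigma$ is a closed connected oriented real surface, and we put $F=f^N:\Sigma^N\rightarrow X^N$. Let $e_j\in H^2(\Sigma^N,\Z)$ be the pull-back of the orientation class of the $j$-th factor. For any $\gamma\in H^{\rm even}(X^N,\Q)$ with degree $0$ component $\gamma_0$, we have
\begin{eqnarray}\label{eqint}
\int_{\Sigma^N}F^*\gamma\cdot\prod_{j=1}^N\Big(1+\frac{e_j}{m}\Big)=\frac{\gamma_0}{m^N}.
\end{eqnarray}
Indeed, for $J\subset\{1,\ldots,N\}$, the integral of $F^*\gamma\cdot\prod_{j\in J}e_j$ is the value of $\gamma$ on a cross product of homology classes, with the class of a point in the positions $j\in J$ and $\sigma$ in the other positions. This product is torsion unless $J=\{1,\ldots,N\}$.

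We attach two characteristic classes to $P$. The first one is the obstruction $w\in H^2(X^N,\Z/s)$ to lifting $P$ to ${\rm SL}_s(\C)$. We normalize the signs so that $w$ has Bockstein $\alpha(P)$, and $w=c_1(V)$ modulo $s$ when $P$ is the projectivization of a vector bundle $V$. The classes $w/s$ and $\sum_j\pr_j^*b$ in $H^2(X^N,\Q/\Z)$ have the same Bockstein, so there is a class $u\in H^2(X^N,\Q)$ such that
\begin{eqnarray}\label{eqw}
\frac{w}{s}=u+\sum_j\pr_j^*b\,\,{\rm in}\,\,H^2(X^N,\Q/\Z).
\end{eqnarray}
The second one is the class $\kappa(P)\in H^{\rm even}(X^N,\Q)$ whose value on the projectivization of $V$ is $\ch(V)\exp(-c_1(V)/s)$. It is defined for all ${\rm PGL}_s(\C)$-bundles, because $H^*(B{\rm PGL}_s(\C),\Q)$ is the ring of symmetric polynomials in the Chern roots that are invariant under a simultaneous translation of the roots. Its degree $0$ component is $s$.

The cohomology of $\Sigma^N$ has no torsion, so $F^*P$ is the projectivization of a vector bundle $V$ of rank $s$. By (\ref{eqw}), the equality
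\begin{eqnarray}\label{eqc1}
\frac{c_1(V)}{s}=F^*u+\sum_j\frac{e_j}{m}
\end{eqnarray}
holds modulo $H^2(\Sigma^N,\Z)$. After tensoring $V$ by a line bundle, we may assume that it holds in $H^2(\Sigma^N,\Q)$. As $e_j^2=0$, we then have
$$\ch(V)=F^*\big(\kappa(P)\exp(u)\big)\cdot\prod_{j=1}^N\Big(1+\frac{e_j}{m}\Big).$$
Formula (\ref{eqint}) gives $\int_{\Sigma^N}\ch(V)=s/m^N$. The manifold $\Sigma^N$ is stably parallelizable, so this number is an integer by the differentiable Riemann--Roch theorem \cite{AH}.
\end{proof}

This proves Proposition \ref{propindex} and Theorem \ref{theoquant}, hence also the assertion of Theorem \ref{theomain} concerning $H^3(X,\Z)$.

\section{Rational maps from symmetric products and the proof of Theorem \ref{theomain}}\label{secsym}

Let $X$ be a smooth complex projective variety of dimension $n\geq1$, with a base point $x_0$. Let $A$ be its Albanese variety, $q=\dim A$, and let $\alb_N:X^{(N)}\rightarrow A$ be the sum map on the $N$-th symmetric product. We identify $H_1(X^{(N)},\Z)$ with $H_1(X,\Z)$ in the usual way.

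For large $N$, the map $\alb_N$ is surjective with irreducible general fiber. Indeed, let $C\subset X$ be a smooth complete intersection of ample divisors, of dimension $1$. By the Lefschetz theorem and Riemann--Roch, $C^{(N)}\rightarrow A$ is surjective with connected fibers for large $N$. If $X^{(N)}\rightarrow A'\rightarrow A$ is the Stein factorization of $\alb_N$, then $C^{(N)}$ maps onto $A'$ for dimension reasons, so $A'=A$. The general fiber of $\alb_N$ is thus connected, and it is normal since $X^{(N)}$ is normal.

The goal of this section is the following result.

\begin{prop}\label{propRC} Assume that $X$ has bounded $\CH_0$. Then there exist an integer $d\geq1$, a smooth projective variety $Y$ and a morphism $\psi:Y\rightarrow X^{(d)}$ such that

(a) $\alb_d\circ\psi:Y\rightarrow A$ is surjective with rationally connected general fiber;

(b) $\psi_*:H_1(Y,\Z)\rightarrow H_1(X,\Z)$ is surjective.
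\end{prop}

\begin{proof}[End of the proof of Theorem \ref{theomain}] A surjective morphism of smooth projective varieties with rationally connected general fiber induces an isomorphism of fundamental groups \cite[Theorem 5.2]{kollar}. By (a), the composite
$$H_1(Y,\Z)\rightarrow H_1(X,\Z)\rightarrow H_1(A,\Z)$$
is thus an isomorphism. By (b), both arrows are isomorphisms. Hence $H_1(X,\Z)$ has no torsion, and neither does $H^2(X,\Z)$.
\end{proof}

For the proof of Proposition \ref{propRC}, we need a rigidity statement for dominant rational maps. It is a variant of the results of \cite{HKP} on deformations of surjective morphisms.

\begin{lemm}\label{lerigid} Let $W,\,T,\,R$ be smooth complex projective varieties, with $R$ not uniruled. Let $f:W\times T\dashrightarrow R$ be a rational map whose restriction to $W\times\{t\}$ is dominant for general $t$. Then, at a general point $(w,t)$, we have $df(0,v)=0$ for every vector $v\in T_{T,t}$ annihilated by $H^0(T,\Omega^1_T)$.
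\end{lemm}

\begin{proof} We may assume that $e:=\dim R>0$. The map $f$ is defined away from codimension $2$. Hence $f^*K_R$ extends to a line bundle $\mathcal{N}$ on $W\times T$, and the pull-back of forms extends to a morphism
$$\eta=\sum_i\eta_i:\mathcal{N}\rightarrow\Omega^e_{W\times T}=\bigoplus_i\Omega_W^{e-i}\boxtimes\Omega^i_T.$$
As $R$ is not uniruled, $K_R$ is pseudo-effective \cite{BDPP}, and so is $\mathcal{N}$. It follows that $\mathcal{N}$ has nonnegative degree on the curves $\{w\}\times\Gamma$, where $\Gamma\subset T$ is a complete intersection of very ample divisors, since these curves cover $W\times T$.

The dominance assumption says that $\eta_0\not=0$. For general $w$, the line bundle $\mathcal{N}_w:=\mathcal{N}_{\mid\{w\}\times T}$ thus has a nonzero morphism to a trivial vector bundle, so $\mathcal{N}_w^{-1}$ is effective. Its degree on $\Gamma$ being $\leq0$, it is trivial. The restriction of $\eta_1$ to $\{w\}\times T$ is then an element of $\Omega^{e-1}_{W,w}\otimes H^0(T,\Omega_T^1)$. For $v$ as in the statement, we get
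$$df(u_1,0)\wedge\ldots\wedge df(u_{e-1},0)\wedge df(0,v)=0$$
for all $u_1,\ldots,u_{e-1}\in T_{W,w}$. Since $df$ maps $T_{W,w}$ onto the tangent space of $R$, this forces $df(0,v)=0$.
\end{proof}

\begin{lemm}\label{lefactor} Let $f:X^{(N)}\dashrightarrow R$ be a dominant rational map to a smooth projective variety of dimension $e$ which is not uniruled. Assume that $N\geq e+q+1$ and that $\alb_N$ is surjective with irreducible general fiber. Then $f$ factors rationally through $\alb_N$.
\end{lemm}

\begin{proof} Let $g:X^N\dashrightarrow R$ be the induced symmetric map, and let $(x_1,\ldots,x_N)$ be a general point of $X^N$. The $N$ subspaces $dg(T_{X,x_j})$ span the tangent space of $R$, hence $e$ of them do. By symmetry, any $e$ of them do. We can thus apply Lemma \ref{lerigid} with $W=X^e$ and $T$ a desingularization of $X^{(N-e)}$. A holomorphic $1$-form on $T$ pulls back to a symmetric $1$-form on $X^{N-e}$, that is, to a form coming from $A$ by the sum map. Let
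$$\mathcal{K}\subset\bigoplus_{j=1}^N T_{X,x_j}$$
be the kernel of the differential of the sum map $X^N\rightarrow A$. The lemma says that $dg$ annihilates the vectors of $\mathcal{K}$ whose first $e$ components vanish. By symmetry, it annihilates all vectors of $\mathcal{K}$ having at least $e$ zero components.

The kernel of a matrix of rank $\leq q$ is spanned by vectors with at most $q+1$ nonzero coordinates. As $N\geq e+q+1$, we conclude that $dg(\mathcal{K})=0$. Hence $f$ is constant on the general fiber of $\alb_N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propRC}] Let $d\geq1$ be as in the definition of boundedness. Choose $N\geq dn+q+1$ such that $\alb_N$ is surjective with irreducible general fiber. The generic point of $X^{(N)}$ defines an effective $0$-cycle $\gamma_N$ of degree $N$ on $X$ over $\C(X^{(N)})$. By assumption, $\gamma_N-(N-d)x_0$ is rationally equivalent to an effective cycle of degree $d$, which gives a rational map $X^{(N)}\dashrightarrow X^{(d)}$. Let $\psi:Y\rightarrow X^{(d)}$ be a desingularization of the closure of its image, and let $\phi:X^{(N)}\dashrightarrow Y$ be the induced dominant map.

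On a small enough dense smooth open set $U\subset X^{(N)}$, the map $\phi$ is a morphism and the two families of $0$-cycles
$$u\mapsto u,\qquad u\mapsto\psi(\phi(u))+(N-d)x_0$$
are rationally equivalent in $U\times X$. This has two consequences. First,
\begin{eqnarray}\label{eqalb}
\alb_d\circ\psi\circ\phi=\alb_N.
\end{eqnarray}
Second, the two families induce the same map $H_1(U,\Z)\rightarrow H_1(X,\Z)$. For the first family this map is surjective, as $X^{(N)}$ is normal. For the second family it factors through $\psi_*$. This proves (b).

Let $\rho:Y\dashrightarrow R$ be the maximal rationally connected fibration of $Y$, with $R$ smooth and projective. The variety $R$ is not uniruled \cite{GHS}, and $\dim R\leq dn$. By Lemma \ref{lefactor}, we have $\rho\circ\phi=h\circ\alb_N$ for some dominant map $h:A\dashrightarrow R$. On the other hand, $A$ contains no rational curve, so $\alb_d\circ\psi=h'\circ\rho$ for some map $h':R\dashrightarrow A$. By (\ref{eqalb}), $h'\circ h$ is the identity. Thus $h$ and $h'$ are birational, which proves (a).
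\end{proof}

\section{Zero-cycles on surfaces}\label{secsurf}

We prove Theorem \ref{theosurf} in this section. A correspondence $\Gamma\in\CH^2(S\times S)$ acts by $\Gamma_*z=\pr_{2*}(\Gamma\cdot\pr_1^*z)$. The main point is the following statement.

\begin{prop}\label{propdiag} Let $S$ be a smooth complex projective surface with bounded $\CH_0$. Then there are curves $C,\,D\subset S$ and a decomposition
\begin{eqnarray}\label{eqdiag}
\Delta_S=\Gamma_1+\Gamma_2+\Gamma_3\,\,{\rm in}\,\,\CH^2(S\times S),
\end{eqnarray}
where $\Gamma_1$ is supported on $S\times C$, $\Gamma_2$ is supported on $D\times S$, and the class of $\Gamma_3$ in $H^4(S\times S,\Z)$ is zero. If $q(S)=0$, one can take for $\Gamma_1$ a multiple of $S\times\{x_0\}$.
\end{prop}

\begin{proof} By Theorem \ref{theomain}, $H^*(S,\Z)$ has no torsion, so that
$$H^4(S\times S,\Z)=\bigoplus_{i+j=4}H^i(S,\Z)\otimes H^j(S,\Z).$$
We refer to the summands as the types $(i,j)$. By Mumford's theorem $p_g(S)=0$, so $H^2(S,\Z)$ is generated by classes of curves. The classes of types $(0,4)$, $(2,2)$ and $(4,0)$ are therefore integral combinations of classes of cycles $S\times\{x_0\}$, $D_1\times D_2$ and $\{x_0\}\times S$, with $D_1,\,D_2$ curves. This concludes the proof when $q(S)=0$.

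Assume now $q(S)>0$. As $p_g(S)=0$, the image of the Albanese map is a smooth curve $B\subset A$, and we write $a:S\rightarrow B$ for the induced map. Let $\psi:Y\rightarrow S^{(d)}$ be given by Proposition \ref{propRC}. The fiber of $Y\rightarrow A$ over a general point of a general translate of $B$ is smooth and rationally connected. By \cite{GHS}, this translate lifts to $Y$. We get a morphism $B\rightarrow S^{(d)}$ whose composite with $\alb_d$ is a translate of the inclusion of $B$ in $A$.

Let $Z\in\CH^2(B\times S)$ be the corresponding family of $0$-cycles, and let
$$\pi:=(a\times{\rm Id}_S)^*Z\in\CH^2(S\times S).$$
The cycle $\pi$ is supported on $S\times C$ for some curve $C$. As it comes from $B\times S$, its class only has components of types $(0,4)$, $(1,3)$ and $(2,2)$. By construction, $\pi$ acts as the identity on $H_1(S,\Z)=H_1(A,\Z)$. Its component of type $(1,3)$ is therefore equal to that of the diagonal. The transpose ${}^t\pi$ is supported on $C\times S$ and has the same component of type $(3,1)$ as the diagonal. Hence the class of $\Delta_S-\pi-{}^t\pi$ only has components of types $(0,4)$, $(2,2)$ and $(4,0)$, and we conclude as before.
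\end{proof}

To pass from cohomology to Chow groups, we use the nilpotence argument of \cite[Section 2]{voisinjems}. The universal triviality of $\CH_0$ for surfaces with $\CH_0(S)=\Z$ and torsion-free cohomology is proved there and in \cite{ACP}.

\begin{proof}[Proof of Theorem \ref{theosurf}] Assume that $S$ has bounded $\CH_0$. Then $\CH_0(S)$ is finite dimensional in Mumford's sense, so it is supported on a curve by Roitman's theorem \cite{roitman}. The group $\CH_0(S\times S)$ is then supported on a surface. By \cite[Theorem 1]{BS}, homological and algebraic equivalence coincide for cycles of codimension $2$ on $S\times S$, so the cycle $\Gamma_3$ in (\ref{eqdiag}) is algebraically equivalent to $0$. Such a self-correspondence is nilpotent in $\CH^2(S\times S)$, by \cite{voevodsky}, \cite{voisinnil}. (This holds with integral coefficients: on a smooth projective curve of genus $g$, every divisor class $\xi$ of degree $0$ satisfies $M!\,\xi^{\times M}=0$ for $M>2g$, and the divisibility of the Jacobian then gives $\xi^{\times M}=0$.)

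Let $M$ be such that $\Gamma_3^{\circ M}=0$, and let $L\supset\C$ be a field. By the moving lemma, $\Gamma_2$ acts as $0$ on $\CH_0(S_L)$. On this group we thus have $\Gamma_{1*}={\rm Id}-\Gamma_{3*}$, and
$${\rm Id}=\Gamma_{1*}\circ\big({\rm Id}+\Gamma_{3*}+\ldots+\Gamma_{3*}^{M-1}\big).$$
It follows that every class in $\CH_0(S_L)$ is supported on $C_L$, and is a multiple of $x_0$ if $q(S)=0$.

Conversely, assume that $\CH_0(C_L)\rightarrow\CH_0(S_L)$ is surjective for all $L$. Let $C_i$ be the components of $C$, with geometric genera $g_i$, and choose smooth points $p_i\in C_i(\C)$. Choose also a smooth connected curve $C'\subset S$ through all the $p_i$, and let $g'$ be its genus. By Riemann--Roch on the normalizations of the $C_i$, every class $z\in\CH_0(S_L)$ is the sum of an effective cycle of degree $\sum g_i$ and of a combination of the $p_i$. If $\deg z\geq g'+\sum g_i$, this combination is effective by Riemann--Roch on $C'$. Hence $S$ has bounded $\CH_0$.
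\end{proof}

\section{Zero-cycles on Fano threefolds}\label{secfano}

We first show that linear unboundedness is compatible with the specialization method of \cite{voisininvent} and \cite{CTP}. The corresponding argument for effective cycles appears in \cite{voisinunb}. Working with lengths allows us to use arbitrary resolutions of the type considered in \cite{CTP}, and to compose several specializations. Recall that a morphism $\tau:X'\rightarrow X$ of complex projective varieties is \emph{universally $\CH_0$-trivial} if $\tau_*:\CH_0(X'_L)\rightarrow\CH_0(X_L)$ is an isomorphism for all fields $L\supset\C$. Examples are the birational morphisms between smooth varieties and the blow-up of the nodes of a nodal threefold.

\begin{lemm}\label{lebir} Let $\tau:X'\rightarrow X$ be a birational morphism of integral complex projective varieties. Then $\lambda_X\leq\lambda_{X'}$. If $\tau$ is universally $\CH_0$-trivial, there is an integer $e\geq1$ such that $\lambda_{X'}\leq e\lambda_X$.
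\end{lemm}

\begin{proof} The fields $F_N$ are the same for $X$ and $X'$, and $\tau_*\delta_N=\delta_N$. As $|\tau_*z|\leq|z|$, we get the first inequality.

For the second one, $\tau_*$ being bijective, it suffices to find $e$ with the following property: every closed point $P$ of every $X_L$ is rationally equivalent to $\tau_*z'$ for some cycle $z'$ with $|z'|\leq e\,[L(P):L]$.

If $V\subset X$ is an irreducible subvariety, the class of its generic point in $\CH_0(X_{\C(V)})$ lies in the image of $\tau_*$. Spreading out and using Noetherian induction, we get a finite partition of $X$ into smooth irreducible locally closed subsets $V$, together with cycles $Z_V$ on $V\times X'$, such that the components of $Z_V$ are finite and flat over $V$, and $({\rm Id}\times\tau)_*Z_V$ is rationally equivalent in $V\times X$ to the graph of the inclusion of $V$. Let $e$ be the largest length of the generic fibers of the $Z_V$.

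The point $P$ defines an $L(P)$-point of one of the strata $V$. The fiber of $Z_V$ at this point is a cycle of length $\leq e$ on $X'_{L(P)}$, whose image under $\tau_*$ is rationally equivalent to that point. Its push-forward to $X'_L$ is the desired cycle $z'$.
\end{proof}

In particular, for smooth projective varieties, the boundedness of $\lambda_X$ and linear unboundedness are birationally invariant properties.

\begin{lemm}\label{lespec} Let $\mathcal{X}\rightarrow B$ be a flat projective morphism to an irreducible complex variety, and assume that the fiber $X_0$ over some point $0\in B(\C)$ is integral. Then $\lambda_{X_b}\geq\lambda_{X_0}$ for very general $b\in B$.
\end{lemm}

\begin{proof} The family is defined over a countable algebraically closed subfield $k\subset\C$. Let $b$ lie on no proper subvariety of $B$ defined over $k$. Choose an irreducible curve in $B$ through $0$ and $b$. The geometric generic fiber over this curve is obtained from $X_b$ by an isomorphism of algebraically closed ground fields, so it has the same function $\lambda$. After normalizing, we may thus assume that $B$ is a smooth curve with function field $K$, and work with the fiber $X_{\overline{K}}$.

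Fix $N$, and consider a relation (\ref{eqlambda}) for $X_{\overline{K}}$. After a finite base change, we may assume that the relation holds over $K(X_K^N)$ and that $z_0$ is defined over $K$. The $N$-th fiber power of $\mathcal{X}$ is flat over $B$ and its fiber $X_0^N$ is integral. Its local ring at the generic point of $X_0^N$ is therefore a discrete valuation ring, with fraction field $K(X_K^N)$ and residue field $\C(X_0^N)$.

The specialization map \cite[20.3]{fulton} over this ring sends $\delta_N$ to $\delta_N$, and $z_0$ to a cycle defined over $\C$. It sends a closed point to an effective cycle of the same degree (see \cite[Lemme 2.10]{colliot}), so it does not increase lengths. We obtain a relation (\ref{eqlambda}) for $X_0$ with a cycle of length $\leq|z|$.
\end{proof}

Let $\mathcal{C}$ be the smallest class of smooth complex projective varieties with the following three properties.
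\begin{enumerate}
\item\label{it1} It contains every $X$ such that $H^3(X,\Z)$ has torsion.
\item\label{it2} It is stable under birational equivalence.
\item\label{it3} If a flat projective family over an irreducible base has an integral fiber admitting a universally $\CH_0$-trivial desingularization in $\mathcal{C}$, then the desingularizations of its very general fibers are in $\mathcal{C}$.
\end{enumerate}

\begin{prop}\label{propclass} Every variety in $\mathcal{C}$ is linearly unbounded.
\end{prop}

\begin{proof} The class of linearly unbounded smooth projective varieties has property \ref{it1} by Theorem \ref{theoquant}, and property \ref{it2} by Lemma \ref{lebir}. In the situation of \ref{it3}, let $\widetilde{X}_0$ and $\widetilde{X}_b$ be the desingularizations of the special and very general fibers. Lemmas \ref{lebir} and \ref{lespec} give
$$\lambda_{\widetilde{X}_b}\geq\lambda_{X_b}\geq\lambda_{X_0}\geq\frac{1}{e}\lambda_{\widetilde{X}_0},$$
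so this class also has property \ref{it3}.
\end{proof}

\begin{example}{\rm The Artin--Mumford threefold is the desingularization of a nodal quartic double solid, so the very general quartic double solid belongs to $\mathcal{C}$, as in \cite{voisininvent}. Write its equation as
$$w^2=t^4+f_2t^2+f_3t+f_4,$$
where $f_i$ is a ternary form of degree $i$. Putting $z=w+t^2$ and $y=2(2z+f_2)t+f_3$, we see that it is birational to the sextic hypersurface
$$y^2=f_3^2-4(2z+f_2)(f_4-z^2)$$
in $\PP(1,1,1,2,3)$. The singularities of this hypersurface are the $12$ nodes given by $y=f_3=2z+f_2=f_4-z^2=0$. Hence the very general sextic in $\PP(1,1,1,2,3)$, that is, the very general double Veronese cone, belongs to $\mathcal{C}$.}
\end{example}

For the full list of families, we use the work of Hassett and Tschinkel. The conclusion of \cite[Theorem 1]{HT} is stated as the failure of stable rationality. Its proof reduces each family to a variety with torsion in $H^3$ by operations \ref{it2} and \ref{it3}, using the degenerations of \cite{voisininvent}, \cite{CTP}, \cite{beauville} and \cite{HKT}. It thus gives the following statement.

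\begin{theo}\label{theoHT} (See \cite[Theorem 1 and its proof]{HT}.) A very general member of a deformation family of smooth complex Fano threefolds belongs to $\mathcal{C}$, unless it is rational or birational to a smooth cubic threefold.
\end{theo}

\begin{proof}[Proof of Theorem \ref{theofano}] Statement (b) follows from Theorem \ref{theoHT} and Proposition \ref{propclass}.

For (a), by Lemma \ref{lebir} we only have to consider $\PP^3$, for which $\lambda=0$, and a smooth cubic threefold $X$. Let $h\in\CH_0(X)$ be the class of the intersection of $X$ with a line. We show by induction that $\delta_N=\pm y_N$ modulo cycles defined over $\C$, for some point $y_N\in X(F_N)$.

Any point $y\in X(L)$ has the property that $-y$ is equal to the class of an $L$-point, modulo cycles defined over $\C$. Indeed, the line joining $y$ to a general point $p\in X(\C)$ is not contained in $X$, and its third intersection point has class $h-p-y$. We may thus assume that $\delta_N=y_N$ modulo cycles defined over $\C$. The line through $y_N$ and the generic point $x_{N+1}$ is not contained in $X$, and its third intersection point $y_{N+1}$ satisfies $y_N+x_{N+1}=h-y_{N+1}$. This completes the induction, and shows that $\lambda_X\leq1$.
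\end{proof}

\begin{rema}{\rm Proposition \ref{propclass} is not restricted to threefolds. For instance, the degeneration constructed in \cite{HPT} shows that a very general hypersurface of bidegree $(2,2)$ in $\PP^2\times\PP^3$ belongs to $\mathcal{C}$, so it has unbounded $\CH_0$. The same paper proves that the rational members are dense in this family, and these have bounded $\CH_0$.}
\end{rema}

\end{document}
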